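\documentclass[11pt,reqno]{amsart}

\usepackage[american]{babel}
\usepackage{amsmath}
\usepackage{dsfont,mathtools,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathds{E}}
\newcommand{\Prob}{\mathds{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IND}{{\bf 1}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\Davg}{\cD^{\scriptscriptstyle\rm Avg}}
\newcommand{\Drw}{\cD^{\scriptscriptstyle\rm RW}}
\newcommand{\Dlen}{\cD^{\scriptscriptstyle\rm len}}
\newcommand{\tavg}{t_{\rm mix}^{\scriptscriptstyle\rm Avg}}
\newcommand{\trw}{t_{\rm mix}^{\scriptscriptstyle\rm RW}}
\newcommand{\tlen}{t_{\rm len}}
\newcommand{\trel}{t_{\rm rel}}
\DeclareMathOperator{\diam}{diam}

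\title[The mixing time of the Averaging process]{The mixing time of the Averaging process\\ on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; secondary 60J27; 82C20.}
\keywords{mixing of Markov chains; averaging process; heat kernel; hypercontractivity}

\begin{document}

\begin{abstract}
We determine the $L^1$-mixing time of the averaging process on every finite weighted graph, up to a universal constant factor. It is the larger of two times, both defined by a single random walk. The first is the mixing time of the walk. The second is the time at which its trajectory reaches a length of order $\log n$, where $n$ is the number of vertices, distances are measured through the heat kernel, and any jump may be charged one unit. The same length gives the order of the entropy of the averaging process at all times. On unweighted vertex-transitive graphs of degree $d$, the answer reduces to the mixing time of the walk plus $(\log n)/d$.
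\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices and edge weights $c_{xy}>0$. We call $G$ \emph{unweighted} if $c_{xy}\equiv1$. In the averaging process ${\rm Avg}(G)$, a unit of mass is distributed over $V$, the edges ring independently at rates $c_{xy}$, and a ring replaces the masses at the two endpoints by their mean. The mass distribution $\eta_t$ converges to the uniform measure $\pi$. Its expectation is the law of the random walk ${\rm RW}(G)$, which crosses the edge $xy$ at rate $c_{xy}/2$. We denote this walk by $(X_t)_{t\ge0}$ and its transition kernel by $p_t$. For both processes the worst initial conditions are Dirac masses, and we set
\[
\Davg(t):=\max_{x\in V}\E_x\big[\|\eta_t-\pi\|_{\rm TV}\big]\ ,\qquad
\Drw(t):=\max_{x\in V}\|p_t(x,\cdot)-\pi\|_{\rm TV}\ .
\]
The mixing times $\tavg$ and $\trw$ are the first times at which these functions are at most $1/4$. Thus $\tavg$ is the $L^1$-mixing time of \cite{CQS23}.

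A basic problem since the work of Aldous and Lanoue \cite{AL} has been to read $\tavg$ off the graph. Two obstructions to mixing are known. The mass has to be transported, which gives $\tavg\ge\trw$. It also has to be fragmented, which on unweighted graphs takes a time of order at least $(\log n)/\langle{\rm deg}\rangle$, where $\langle{\rm deg}\rangle$ is the average degree \cite{MSW}. Transport determines the mixing time on finite-dimensional graphs \cite{QS} and on the hypercube \cite{CQS23}. Fragmentation determines it on complete graphs \cite{CDSZ} and on complete bipartite graphs \cite{CQS23}. Random regular graphs, where the two effects compete, have been studied recently in \cite{CQS26,YZ}.

For a general graph, the spectral estimate of \cite{AL} locates $\tavg$ between $\trel$ and $\trel\log n$, where $\trel$ is the relaxation time of the walk. Movassagh, Szegedy and Wang \cite[Conj.\ 1]{MSW} proposed the formula $\trel+(\log n)/\langle{\rm deg}\rangle$ for its order. This fails on the hypercube \cite{CQS23}, and it still fails if $\trel$ is replaced by $\trw$, see Section \ref{sec:examples}.

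In this paper we find the order of $\tavg$ on every weighted graph. The two obstructions can alternate along the trajectory of a piece of mass, on many different scales. We show that once this is taken into account, no further obstruction exists.

To state the result, define the \emph{heat kernel metric}
\begin{equation}\label{eq:metric}
\varrho(x,y):=-\log\,\sup_{t\ge0}p_t(x,y)\ ,\qquad x,y\in V\ .
\end{equation}
Diameters and balls always refer to this metric. List the vertices visited by the walk during $[0,t]$ in chronological order, with repetitions, and cut the list into consecutive nonempty segments $S_1,\dots,S_k$. The \emph{length} of the trajectory is
\begin{equation}\label{eq:length}
\ell_t:=\min\sum_{i=1}^k\big(1+\diam S_i\big)\ ,
\end{equation}
where the minimum is over all such decompositions, with $k\geq 1$ arbitrary. A single segment measures how far the walk has traveled. Segments made of one vertex count its jumps. Finally, let
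\[
N:=\frac{\log n}{50}\ ,\qquad \Dlen(t):=\max_{x\in V}\Prob_x(\ell_t<N)\ ,\qquad \tlen:=\inf\big\{t\ge0:\Dlen(t)\le\tfrac12\big\}\ .
\]
We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{theorem}[Mixing time on arbitrary graphs]\label{th:main}
There is a universal constant $C$ such that, for every finite connected weighted graph,
\[
\max\big\{\trw,\,\tlen\big\}\ \le\ \tavg\ \le\ C\,\max\big\{\trw,\,\tlen\big\}\ .
\]
\end{theorem}

No assumption is made on degrees, weights or symmetries. On unweighted vertex-transitive graphs we evaluate this formula, and find that a corrected form of the conjecture in \cite{MSW} holds.

\begin{theorem}[Mixing time on vertex-transitive graphs]\label{th:transitive}
For every finite connected unweighted vertex-transitive graph of degree $d$,
\[
\tavg\ \asymp\ \trw+\frac{\log n}{d}\ .
\]
\end{theorem}

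Theorem \ref{th:main} rests on a pathwise description of fragmentation, valid at all times. Couple the two processes so that, given the rings, $X_t$ has law $\eta_t$ (see Section \ref{sec:coupling}), and put
\[
\cI_t:=-\log\eta_t(X_t)\ .
\]
In words, $e^{-\cI_t}$ is the mass of the vertex that hosts a typical particle of mass. The next result says that $\cI_t$ is of the order of $\ell_t$, up to errors with exponential tails.

\begin{theorem}[Mass and length]\label{th:mass}
For every finite connected weighted graph, all $x\in V$, $t\ge0$ and $\lambda,u>0$,
\begin{align}
\Prob_x\big(\ell_t\le\lambda\,,\ \cI_t\ge u\big)&\le e^{5\lambda-u/4}\ ,\label{eq:short}\\
\Prob_x\big(\ell_t\ge\lambda\,,\ \cI_t\le u\big)&\le 2\,e^{u/2-\lambda/144}\ .\label{eq:long}
\end{align}
In particular, the entropy $H(\eta):=-\sum_y\eta(y)\log\eta(y)$ satisfies
\begin{equation}\label{eq:entropy}
1+\E_x\big[H(\eta_t)\big]\ \asymp\ \E_x[\ell_t]\ .
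\end{equation}
\end{theorem}

These results concern orders of magnitude. We do not optimize the constants, and we make no claim about cutoff.

Section \ref{sec:general} collects general facts, examples and comments on the proofs. Theorem \ref{th:mass} is proved in Section \ref{sec:mass}, Theorem \ref{th:main} in Section \ref{sec:mixing}, and Theorem \ref{th:transitive} in Section \ref{sec:transitive}. The appendix contains the proof of a hypercontractive estimate.

\section{The Averaging process and the random walk: general facts}\label{sec:general}

\subsection{A common construction}\label{sec:coupling}
Let $\omega$ be the Poisson process of rings on $E\times\R_+$. Toss an independent fair coin at each ring, and call the ring \emph{active} if the coin shows heads. The active and the inactive rings form two independent Poisson processes $Z$ and $Z'$, each of intensity $c_{xy}/2$ on the edge $xy$, and $\omega=Z+Z'$. Let $X$ cross every active ring on an edge incident to its current position. Then $X$ is ${\rm RW}(G)$. It is the infinitesimal chunk of mass used in \cite{AL,CDSZ,CQS24}.

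Let $M_{s,t}$ be the ordered product of the averaging matrices of the rings in $(s,t]$. This matrix is doubly stochastic and has mean $p_{t-s}$. Given $\omega$, the process $X$ is a Markov chain with transition matrices $M_{s,t}$. Under $\Prob_x$ we start from $X_0=x$ and $\eta_0=\IND_x$, so that
\begin{equation}\label{eq:quenched}
\eta_t(y)=M_{0,t}(x,y)=\Prob_x(X_t=y\,|\,\omega)\ .
\end{equation}

We use the following known estimates:
\begin{gather}
\Drw(t)\le\Davg(t)\le\sqrt n\,e^{-t/(2\trel)}\ ,\label{eq:known1}\\
\Drw(k\,\trw)\le2^{-k}\quad(k=1,2,\dots)\ ,\qquad \trw\ge\trel\log2\ .\label{eq:known2}
\end{gather}
The first inequality in \eqref{eq:known1} is Jensen's inequality, and the second follows from \cite[Prop.\ 2]{AL}. See \cite[Sect.\ 2]{CQS23} for a review, and \cite{LP} for \eqref{eq:known2}.

\subsection{The heat kernel metric}
The function $\varrho$ is symmetric, vanishes exactly on the diagonal, and satisfies the triangle inequality by the Chapman--Kolmogorov equation. It is a finite-graph relative of the Green metric, for which see \cite{BHM}. We write $B(x,K):=\{y:\varrho(x,y)\le K\}$, and $X[s,t]$ for the set of vertices visited during $[s,t]$. Recall that $t\mapsto p_t(x,x)$ decreases continuously from $1$ to $1/n$.

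\begin{lemma}\label{lem:metric}
For all $x\in V$ and $K,t\ge0$, the following hold.
\begin{enumerate}
\item[(a)] $|B(x,K)|\le4e^{2K}$.
\item[(b)] If $y\in B(x,K)$, then $p_t(y,y)\ge e^{-2K}p_t(x,x)$ and $p_t(x,y)\le e^Kp_t(x,x)$.
\item[(c)] For every $y\in V$, one has $\E_x\big[e^{\diam X[0,t]/4}\,\IND_{X_t=y}\big]\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starr's maximal inequality \cite{Starr} (see also \cite{BHP}) states that $\|\sup_{k\ge0}|P^{2k}f|\|_2\le2\|f\|_2$ for every reversible Markov kernel $P$. Apply it to $P=p_\varepsilon$ and $f=\IND_x$, and let $\varepsilon\to0$. This gives $\sum_y e^{-2\varrho(x,y)}\le4$, which implies (a).

For every $s\ge0$ we have $p_t(y,y)\ge p_{t+2s}(y,y)\ge p_s(x,y)^2p_t(x,x)$. Optimizing over $s$ gives the first bound in (b). The second follows from the first, with $x$ and $y$ exchanged, and from $p_t(x,y)^2\le p_t(x,x)p_t(y,y)$.

If $\diam X[0,t]>K$, then the walk leaves $B(y,K/2)$, or starts outside it. Stop at the first time it is outside this ball. From there, the probability of being at $y$ at time $t$ is at most $e^{-K/2}$. Hence $\Prob_x(\diam X[0,t]>K,\,X_t=y)\le e^{-K/2}$, and the expectation in (c) is at most $1+\int_0^\infty\frac14e^{K/4}e^{-K/2}\,\dd K=2$.
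\end{proof}

Two properties of the length are immediate from \eqref{eq:length}. First,
\begin{equation}\label{eq:jumps}
1\le\ell_t\le1+\#\{\text{jumps of $X$ in }[0,t]\}\ .
\end{equation}
Second, the length of a trajectory is at least the length of its restriction to any time interval. Thus $\Dlen$ is nonincreasing. It is also right-continuous, so the Markov property gives
\begin{equation}\label{eq:lenk}
\Dlen(k\,\tlen)\le2^{-k}\ ,\qquad k=1,2,\dots
\end{equation}

\subsection{Examples and summary of the proofs}\label{sec:examples}
In the examples below, $n$ is large.

\subsubsection{Complete bipartite graphs}
On $K_{m,n-m}$, with $m\le n/2$, distinct vertices are at distance at least $\log(n/2)$. So the length counts jumps until it reaches $N$, and $\tlen\asymp(\log n)/m$. This is the order found in \cite{CQS23}.

\subsubsection{A star with a clique}
Take a star, and join $\lfloor n^{3/4}\rfloor$ of its leaves to each other. Then $\trw\asymp1$ and $\langle{\rm deg}\rangle\asymp\sqrt n$. A walk started at a leaf outside the clique is unlikely to enter the clique before time $\log n$. Until it does, it makes $O(1+t)$ jumps by time $t$ on average. By \eqref{eq:jumps} and \eqref{eq:known1}, $\tavg\asymp\log n$, whereas $\trw+(\log n)/\langle{\rm deg}\rangle\asymp1$.

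\subsubsection{A graph with two scales}
Split $V$ into groups of $q$ vertices, with $2\le q\le n^{1/200}$. Let $c_{xy}=n$ inside the groups and $c_{xy}=1/n$ between them. The walk changes group at a rate of order $1$, and $\trw\asymp1$. Distances are $\log q+O(1)$ inside a group and at least $\log(n-q)$ between groups. A cheap decomposition must therefore cut at every change of group, and pays about $\log q$ for each sojourn. Hence
\[
\tavg\asymp\tlen\asymp\frac{\log n}{\log q}\ .
\]
This weighted graph is vertex-transitive, and its walk makes $\log n$ jumps in time $o(1)$. So Theorem \ref{th:transitive} does not extend to weighted graphs, and for large $q$ neither of the two extreme decompositions in \eqref{eq:length} gives the right answer.

\subsubsection{Strategy}
The bound \eqref{eq:short} comes from a maximum principle: while the walk stays in a ball of radius $K$, the mass around it remains above $e^{-O(K)}$.

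For \eqref{eq:long}, we view $\eta_t(y)$ as a noisy version of the indicator of $\{X_t=y\}$, the noise being the inactive rings. Ordinary hypercontractivity is of no use here, because a single unlikely ring can carry an arbitrary amount of information. We use the hypercontractive inequality for \emph{global} functions of Keevash, Lifshitz, Long and Minzer \cite{KLLM}. Its hypothesis is that an event stays unlikely after conditioning on a few coordinates. The length is designed so that long trajectories have this property, since a prescribed ring can save at most one cut in \eqref{eq:length}.

To pass from Theorem \ref{th:mass} to Theorem \ref{th:main}, we show that the noise created in one time interval is damped by the fragmentation in the next one. This step uses a variant of the representation of the noise in \cite{QS} and \cite[Sect.\ 2.2]{CQS23}.

\section{Mass and length}\label{sec:mass}

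In this section we prove Theorem \ref{th:mass}.

\subsection{Short trajectories carry large masses}

\begin{lemma}\label{lem:max}
Fix $x\in V$ and $K\ge1$. Let $\tau$ be the exit time of $X$ from $B:=B(x,K)$, and let $W:=\sup_{s<\tau}\cI_s$. Then
\[
\Prob_x(W>u)\le8\,e^{4K-u/2}\quad\text{for all }u>0\ ,\qquad\text{and}\qquad \E_x\big[e^{(W+\log2)/4}\big]\le e^{4K}\ .
\]
\end{lemma}

\begin{proof}
Put $q:=e^{-u/2}$ and $\sigma:=\inf\{s:\eta_s(X_s)<q^2\}$, so that $\{W>u\}=\{\sigma<\tau\}$. Consider the mass that has been stopped,
\[
\nu_s(y):=\Prob_x(\sigma\le s\,,\ X_s=y\,|\,\omega)\le\eta_s(y)\ .
\]
We claim that $\nu_s(y)\le q^2$ for all $s$ and $y$. This holds at time $0$, and $\nu_s$ changes only at rings. Consider a ring at time $s$. If $\eta_s(y)<q^2$, the claim at $y$ is clear. Otherwise no particle is stopped at $y$ at time $s$, so $\nu_s(y)$ is an average of values of $\nu_{s^-}$. The claim follows by induction over the rings.

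Therefore $\Prob_x(\sigma\le S,\,X_S\in B)\le q^2|B|$ for every $S>0$. After time $\sigma$, which is a stopping time for the rings and the coins, $X$ is again a random walk. Since $p_{S-\sigma}(y,y)\ge p_S(y,y)$, we obtain
\begin{equation}\label{eq:stopped}
\Prob_x(\sigma\le S\,,\ X_\sigma\in B)\le\frac{q^2\,|B|}{\min_{y\in B}p_S(y,y)}\ .
\end{equation}
If $q\le1/n$, the right-hand side is at most $q|B|$, and we conclude by letting $S\to\infty$ and using Lemma \ref{lem:metric}(a). Otherwise, choose $S$ such that $p_S(x,x)=q$. By Lemma \ref{lem:metric}(a)--(b), the right-hand side of \eqref{eq:stopped} is at most $4e^{4K}q$, and
\[
\Prob_x(\tau>S)\le\Prob_x(X_S\in B)\le4e^{3K}q\ .
\]
On $\{\sigma<\tau\}$, either $\tau>S$ or the event in \eqref{eq:stopped} occurs. This proves the tail bound.

A nonnegative random variable with tail at most $Ae^{-u/2}$, where $A\ge1$, has exponential moment of order $1/4$ at most $2\sqrt A$. Hence $\E_x[e^{(W+\log2)/4}]\le2^{1/4}\cdot2\sqrt8\,e^{2K}\le e^{2+2K}\le e^{4K}$.
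\end{proof}

\begin{proof}[Proof of \eqref{eq:short}]
Fix a sequence $\mathbf K=(K_1,\dots,K_k)$ of positive integers. Let $\tau_0:=0$, and let $\tau_i$ be the first time after $\tau_{i-1}$ at which $X$ leaves $B(X_{\tau_{i-1}},K_i)$. Define
\[
W_i:=\sup_{\tau_{i-1}\le s<\tau_i}\Big(-\log M_{\tau_{i-1},s}(X_{\tau_{i-1}},X_s)\Big)\ ,\qquad \Sigma_{\mathbf K}:=\sum_{i=1}^k(W_i+\log2)\ ,
\]
with $\tau_i=\infty$ and $W_i=0$ if $\tau_{i-1}=\infty$. By the strong Markov property and Lemma \ref{lem:max},
\begin{equation}\label{eq:mgf}
\E_x\big[e^{\Sigma_{\mathbf K}/4}\big]\le e^{4(K_1+\dots+K_k)}\ .
\end{equation}
Given $\omega$, the jump made at time $\tau_i$ has probability $1/2$. The Chapman--Kolmogorov equation for $M$ thus shows that $\cI_t\le\Sigma_{\mathbf K}$ on the event $\{\tau_k>t\}$.

Suppose now that $\ell_t\le\lambda$. Let $S_1,\dots,S_k$ be an optimal decomposition, and put $K_i:=1+\lfloor\diam S_i\rfloor$, so that $\sum_iK_i\le\lambda$. A ball of radius $K_i$ centered at a vertex of $S_i$ contains $S_i$. By induction on $i$, the time $\tau_i$ therefore comes no earlier than the first time of the segment $S_{i+1}$, and $\tau_k>t$. So $\cI_t\le\Sigma_{\mathbf K}$ for at least one of the sequences $\mathbf K$ with sum at most $\lambda$. There are at most $2^\lambda$ such sequences. A union bound and \eqref{eq:mgf} give
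\[
\Prob_x(\ell_t\le\lambda\,,\ \cI_t\ge u)\le2^\lambda e^{4\lambda}e^{-u/4}\ .\qedhere
\]
\end{proof}

\subsection{Long trajectories carry small masses}
Let $\xi=(\xi_1,\dots,\xi_m)$ be independent random variables with finitely many values, and let $\mathsf E_i$ be the operator that integrates out $\xi_i$. For a function $f$ of $\xi$, a set $S\subset\{1,\dots,m\}$ and $\theta\in[0,1]$, write
\[
f^S:=\prod_{i\in S}(1-\mathsf E_i)\prod_{i\notin S}\mathsf E_i\,f\ ,\qquad
T_\theta f:=\sum_S\theta^{|S|}f^S=\prod_{i=1}^m\big(\theta+(1-\theta)\mathsf E_i\big)f\ .
\]
The components $f^S$ are orthogonal and add up to $f$. The operator $T_\theta$ preserves positivity and expectations. The next lemma is a form of the global hypercontractivity of \cite{KLLM}. We prove it in Appendix \ref{app:hyper}, following their method.

\begin{lemma}\label{lem:hyper}
Suppose that $0\le f\le1$, and that $\E[f\,|\,\xi_S]\le\gamma\,18^{|S|}$ for all $S$, where $\xi_S=(\xi_i)_{i\in S}$. Then $\E\big[(T_{1/8}f)^4\big]\le\gamma\,\E[f]$.
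\end{lemma}

Fix $x$, $t$ and $\lambda$. Divide $(0,t]$ into $m$ slots of equal duration. Set $\xi_i:=\varnothing$ if slot $i$ contains no active ring, $\xi_i:=e$ if it contains exactly one active ring and this is on the edge $e$, and $\xi_i:=*$ otherwise. Take $m$ so large that $\Prob(\xi_i=\varnothing)\ge1/2$. The event $\mathcal G_m:=\{\xi_i\ne*\text{ for all }i\}$ has probability tending to $1$ as $m\to\infty$. On this event, $\xi$ determines the list of visited vertices. Therefore
\[
f_y:=\IND\big\{\mathcal G_m\,,\ X_t=y\,,\ \ell_t\ge\lambda\big\}\ ,\qquad y\in V\ ,
\]
is a function of $\xi$. Note that $\sum_yf_y\le1$.

\begin{lemma}\label{lem:global}
For all $y\in V$ and all $S$, one has $\E_x[f_y\,|\,\xi_S]\le\gamma\,18^{|S|}$, with $\gamma:=3e^{-\lambda/4}$.
\end{lemma}

\begin{proof}
We may assume that $\xi_i\neq*$ for all $i\in S$. Condition further on the set $D$ of active rings in the slots of $S$, together with their times. Then $|D|\le|S|$. Let $Z^\circ$ be an unconditioned copy of $Z$. The conditional law of $Z$ is the law of $Z^\circ\cup D$ given that $Z^\circ$ has no point in these slots, an event of probability at least $2^{-|S|}$. It is thus enough to prove that the trajectory driven by $Z^\circ\cup D$ satisfies
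\begin{equation}\label{eq:forced}
\Prob_x(X_t=y\,,\ \ell_t\ge\lambda)\le3e^{-\lambda/4}\,9^{|D|}\ .
\end{equation}

Each ring in $D$ either does not move the trajectory, or moves it in one of two directions. Fix one of these $3^{|D|}$ patterns. It prescribes moves $x_i\to x_i'$ at times $s_1<\dots<s_k$, for some $k\le|D|$. Put $s_0:=0$, $x_0':=x$, $s_{k+1}:=t$ and $x_{k+1}:=y$. For $0\le i\le k$, let $X^{(i)}$ be the walk driven by $Z^\circ$ alone during $[s_i,s_{i+1}]$ and started at $x_i'$. Let $\delta_i$ be the diameter of its range. These $k+1$ random walks are independent.

If the pattern occurs and $X_t=y$, then the trajectory is the concatenation of the walks $X^{(i)}$, and each $X^{(i)}$ ends at $x_{i+1}$. Cutting at the prescribed moves gives $\ell_t\le\sum_{i=0}^k(1+\delta_i)$. By Markov's inequality and Lemma \ref{lem:metric}(c), the contribution of the pattern to \eqref{eq:forced} is at most
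\[
e^{-\lambda/4}\prod_{i=0}^k\E\Big[e^{(1+\delta_i)/4}\,\IND\big\{X^{(i)}\text{ ends at }x_{i+1}\big\}\Big]\le e^{-\lambda/4}\big(2e^{1/4}\big)^{k+1}\le e^{-\lambda/4}\,3^{|D|+1}\ .
\]
Summing over the patterns proves \eqref{eq:forced}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:long}]
By Lemmas \ref{lem:hyper} and \ref{lem:global}, $\sum_y\E_x[(T_{1/8}f_y)^4]\le\gamma$. Also $\sum_y\E_x[T_{1/8}f_y]\le1$, so H\"older's inequality gives $\sum_y\E_x[(T_{1/8}f_y)^2]\le\gamma^{1/3}$. In terms of the weights $w_k:=\sum_y\sum_{|S|=k}\E_x[(f_y^S)^2]$, we have shown that
\[
\sum_kw_k\le1\ ,\qquad \sum_k2^{-6k}w_k\le\gamma^{1/3}\ .
\]
A second application of H\"older's inequality yields
\begin{equation}\label{eq:weights}
\sum_k2^{-k}w_k\le\gamma^{1/18}\ .
\end{equation}

Next, we estimate $F_y:=\E_x[f_y\,|\,\omega]$, using the symmetry between $Z$ and $Z'$ as in \cite{DKS}. Let $\omega_i$ be the restriction of $\omega$ to slot $i$, and define $\xi_i'$ from $Z'$ as $\xi_i$ was defined from $Z$. If $g(\xi_i)$ has mean zero, then
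\[
\E[g(\xi_i)\,|\,\omega_i]=\E\big[\tfrac12\big(g(\xi_i)+g(\xi_i')\big)\,\big|\,\omega_i\big]\ .
\]
This function has mean zero and second moment at most $\frac12\E[g(\xi_i)^2]$. The pairs $(\xi_i,\omega_i)$ are independent, so conditioning on $\omega$ acts as the tensor product of the operators $\E[\,\cdot\,|\,\omega_i]$. Consequently, the functions $\E_x[f_y^S\,|\,\omega]$ are orthogonal for different $S$, and have second moment at most $2^{-|S|}\E_x[(f_y^S)^2]$. By \eqref{eq:weights},
\[
\sum_y\E_x[F_y^2]\le\gamma^{1/18}\ .
\]
At most $e^u$ vertices satisfy $\eta_t(y)\ge e^{-u}$. By the Cauchy--Schwarz inequality,
\[
\Prob_x\big(\mathcal G_m\,,\ \ell_t\ge\lambda\,,\ \cI_t\le u\big)=\sum_y\E_x\big[F_y\,\IND_{\eta_t(y)\ge e^{-u}}\big]\le\gamma^{1/36}e^{u/2}\le2\,e^{u/2-\lambda/144}\ .
\]
It remains to let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:entropy}]
By \eqref{eq:quenched}, $\E_x[H(\eta_t)]=\E_x[\cI_t]$. Summing \eqref{eq:short} over the values of $\lceil\ell_t\rceil$, and \eqref{eq:long} over the values of $\lfloor\cI_t\rfloor+1$, we find that for $v\ge0$
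\[
\Prob_x\big(\cI_t\ge24\lceil\ell_t\rceil+v\big)\le e^{-v/4}\ ,\qquad
\Prob_x\big(\ell_t\ge144(\lfloor\cI_t\rfloor+1)+v\big)\le4e^{-v/144}\ .
\]
Integrate over $v$ and recall that $\ell_t\ge1$.
\end{proof}

\section{Mixing on arbitrary graphs}\label{sec:mixing}

We deduce Theorem \ref{th:main} from two bounds on the whole function $\Davg$. In both of them,
\[
\cD(t):=\max\big\{\Drw(t),\,\Dlen(t)\big\}\ .
\]

\begin{proposition}[Lower bound]\label{pr:lower}
For all $t\ge0$, one has $\Davg(t)\ge\cD(t)-2n^{-1/12}$.
\end{proposition}

\begin{proof}
The set $A:=\{y:\eta_t(y)>n^{-3/4}\}$ satisfies $\pi(A)\le n^{-1/4}$. By \eqref{eq:quenched}, and by \eqref{eq:short} with $\lambda=N$ and $u=\frac34\log n$,
\[
\E_x[\eta_t(A)]=\Prob_x\big(\cI_t<\tfrac34\log n\big)\ge\Prob_x(\ell_t<N)-n^{\frac1{10}-\frac3{16}}\ .
\]
Hence $\Davg(t)\ge\Dlen(t)-2n^{-1/12}$. The bound by $\Drw(t)$ is \eqref{eq:known1}.
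\end{proof}

For the upper bound, write $|v|_1$ and $|v|_2$ for the $\ell^1$- and $\ell^2$-norms of a row vector $v\in\R^V$ with respect to counting measure. Put $\langle v\rangle:=\sum_yv(y)$.

\begin{lemma}\label{lem:noise}
Let $Q$ be a deterministic nonnegative matrix whose rows satisfy $|Q(y,\cdot)|_2^2\le\kappa$. Then, for all $v\in\R^V$ and $s\ge0$,
\[
\E\big[\,|v(M_{0,s}-p_s)Q|_2^2\,\big]\le\kappa\,|v|_2^2\ .
\]
\end{lemma}

\begin{proof}
Let $v_r:=vM_{0,r}$. The process $Y_r:=v_r\,p_{s-r}\,Q$, $r\in[0,s]$, is a bounded martingale of finite variation, and $Y_s-Y_0=v(M_{0,s}-p_s)Q$. Suppose that the edge $yz$ rings at time $r$, and put $g:=v_{r^-}(z)-v_{r^-}(y)$. Then $|v_r|_2^2$ decreases by $g^2/2$, while $Y$ jumps by $\frac g2(a-b)$, where $a$ and $b$ are the rows of $p_{s-r}Q$ indexed by $y$ and $z$. These rows are convex combinations of rows of $Q$, so $|a-b|_2^2\le|a|_2^2+|b|_2^2\le2\kappa$. Thus the squared norm of each jump of $Y$ is at most $\kappa$ times the corresponding decrease of $|v_r|_2^2$. The decreases add up to at most $|v|_2^2$, and $\E[|Y_s-Y_0|_2^2]$ is the expected sum of the squared jumps.
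\end{proof}

\begin{proposition}[Upper bound]\label{pr:upper}
There are universal constants $C_0,c_0>0$ such that
\[
\Davg(C_0\,s)\le C_0\big(\cD(s)+n^{-c_0}\big)\ ,\qquad s\ge0\ .
\]
\end{proposition}

\begin{proof}
Put $\alpha:=1/7200$ and $\varepsilon:=\cD(s)+2n^{-\alpha/2}$. By \eqref{eq:long} with $\lambda=N$ and $u=\alpha\log n$,
\begin{equation}\label{eq:bad}
\E\Big[\sum_zM_{0,s}(y,z)\,\IND_{M_{0,s}(y,z)>n^{-\alpha}}\Big]=\Prob_y(\cI_s<\alpha\log n)\le\varepsilon\ ,\qquad y\in V\ .
\end{equation}
For $j\ge0$, let $M_j:=M_{2js,(2j+1)s}$ and $M_j':=M_{(2j+1)s,(2j+2)s}$. These matrices are independent. Let $Q_j$ be obtained from $M_j'$ by setting to zero all entries larger than $n^{-\alpha}$. The rows of $Q_j$ have squared $\ell^2$-norm at most $n^{-\alpha}$. Define
\[
v_0:=\IND_x\ ,\qquad v_{j+1}:=v_j(M_j-p_s)\,Q_j\ .
\]
Then $|v_j|_1\le2^j$. Applying Lemma \ref{lem:noise} conditionally on $v_j$ and $Q_j$, we get by induction
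\begin{equation}\label{eq:vj}
\E\big[|v_j|_2^2\big]\le n^{-\alpha j}\ .
\end{equation}

We claim that $\eta_{2js}=v_j+a_j\pi+e_j$, for random $a_j\in\R$ and $e_j\in\R^V$ such that $\E[|e_j|_1]\le4\varepsilon(2^j-1)$. For $j=0$ take $a_0=0$ and $e_0=0$. For the inductive step, use $\pi M_j=\pi M_j'=\pi$ and the identity
\[
v_jM_jM_j'=v_{j+1}+\langle v_j\rangle\pi+v_j(M_j-p_s)(M_j'-Q_j)+\big(v_jp_s-\langle v_j\rangle\pi\big)M_j'\ .
\]
By \eqref{eq:bad} and independence, the third term on the right has expected $\ell^1$-norm at most $2^{j+1}\varepsilon$. The fourth has $\ell^1$-norm at most $2\Drw(s)|v_j|_1\le2^{j+1}\varepsilon$. Let $e_{j+1}$ be the sum of these two terms and of $e_jM_jM_j'$, and let $a_{j+1}:=a_j+\langle v_j\rangle$. Since $|e_jM_jM_j'|_1\le|e_j|_1$, the claim follows.

Conservation of mass gives $1-a_j=\langle v_j+e_j\rangle$, and therefore $\|\eta_{2js}-\pi\|_{\rm TV}\le|v_j|_1+|e_j|_1$. Take $j=2/\alpha$. By \eqref{eq:vj}, $\E[|v_j|_1]\le n^{1/2}\,n^{-1}$. We conclude that $\Davg(2js)\le n^{-1/2}+2^{j+2}\varepsilon$. As $\Davg$ is nonincreasing, this proves the proposition.
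\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $\tavg\ge\trw$ by \eqref{eq:known1}. If $n\le e^{50}$, then $N\le1$ and $\tlen=0$. If $n>e^{50}$ and $t<\tlen$, then Proposition \ref{pr:lower} gives $\Davg(t)\ge\frac12-2n^{-1/12}>\frac14$. This proves the lower bound.

Let $T:=\max\{\trw,\tlen\}$. By \eqref{eq:known2} and \eqref{eq:lenk}, $\cD(kT)\le2^{-k}$. Proposition \ref{pr:upper} then provides universal constants $k$ and $n_0$ such that $\tavg\le C_0kT$ whenever $n\ge n_0$. For $n<n_0$, \eqref{eq:known1} and \eqref{eq:known2} give $\tavg\lesssim\trel\lesssim\trw$.
\end{proof}

\section{Mixing on vertex-transitive graphs}\label{sec:transitive}

We now prove Theorem \ref{th:transitive}. Let $G$ be unweighted and vertex-transitive, of degree $d$. The walk jumps at rate $d/2$, so \eqref{eq:jumps} and Markov's inequality give $\tlen\ge(N-1)/d$. Moreover, $\trel\ge1/d$, and hence $\trw\gtrsim1/d$. Together with Theorem \ref{th:main}, these facts give $\tavg\gtrsim\trw+(\log n)/d$. It remains to prove that
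\begin{equation}\label{eq:goal}
\tlen\lesssim\trw+\frac Nd\ ,
\end{equation}
and we may assume that $N>1$.

The difficulty is that the decomposition in \eqref{eq:length} is chosen after seeing the trajectory. It could take advantage of unusually slow stretches on many different scales. We will show that the probabilities of such stretches are summable over the scales.

\subsection{Exit times}
For $K\ge0$, let
\[
\beta(K):=\inf\{t\ge0:\diam X[0,t]>K\}\ .
\]
By transitivity, the law of $\beta(K)$ does not depend on the starting point. If $xy\in E$, then $p_{2/d}(x,y)\ge1/(ed)$, since this is the probability of making exactly one jump, along $xy$. So every edge has length at most
\[
L:=\log(ed)\ .
\]
Restart the walk at time $\beta(K)$, and let $\beta'(K)$ be the corresponding time for the restarted walk. It is an independent copy of $\beta(K)$, and the triangle inequality gives
\begin{equation}\label{eq:super}
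\beta(2K+L)\ge\beta(K)+\beta'(K)\ .
\end{equation}
This is where we use that the graph is unweighted.

Set $K_*:=\max\{0,\frac12\log(d/8)\}$, so that $L\le4(1+K_*)$. We claim that
\begin{equation}\label{eq:ends}
\E[\beta(K_*)]\le\frac4d\ ,\qquad \E[\beta(N)]\le2\,\trw\ .
\end{equation}
If $d\le8$, then $\beta(K_*)$ is the time of the first jump. If $d>8$, then $|B(X_0,K_*)|\le d/2$ by Lemma \ref{lem:metric}(a), so each jump lands outside this ball with probability at least $1/2$. This proves the first bound. For the second, note that $\pi(B(X_0,N))\le4n^{-24/25}\le1/4$. From any position, the walk is therefore outside $B(X_0,N)$ after time $\trw$ with probability at least $1/2$.

Define the scales
\[
K_j:=2^{-j}(N+L)-L\ ,\qquad j=0,\dots,J\ ,
\]
where $J\ge0$ is the first index such that $K_J<3L$. Then $K_0=N$ and $K_{j-1}=2K_j+L$. Moreover, $K_j\ge L$ for $1\le j\le J$. The proof of the next lemma is in the spirit of the tightness argument of Dekking and Host \cite{DH}.

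\begin{lemma}\label{lem:sum}
With $a:=400\,\trw$, one has
\[
\sum_{j=0}^J\Prob\big(\beta(K_j)>2a\,2^{-j}\big)\le\frac1{40}\ .
\]
\end{lemma}

\begin{proof}
Let $\zeta_j:=2^j\beta(K_j)$, and let $\zeta_j':=2^j\beta'(K_j)$ be its independent copy. By \eqref{eq:super}, $\zeta_{j-1}\ge\frac12(\zeta_j+\zeta_j')$. In particular, $\E[\zeta_j]\le\E[\zeta_0]\le a/200$ by \eqref{eq:ends}, and $\Prob(\zeta_j\le a/2)\ge1/2$.

The function $\psi(z):=\min\{z,a\}$ is concave and nondecreasing. If one of $\zeta_j,\zeta_j'$ exceeds $2a$ and the other is at most $a/2$, then
\[
\psi\Big(\frac{\zeta_j+\zeta_j'}2\Big)-\frac{\psi(\zeta_j)+\psi(\zeta_j')}2\ge\frac a4\ .
\]
In all other cases this difference is nonnegative. Taking expectations, we get
\[
\E[\psi(\zeta_{j-1})]-\E[\psi(\zeta_j)]\ge\frac a4\,\Prob(\zeta_j>2a)\ ,\qquad 1\le j\le J\ .
\]
The left-hand sides add up to at most $\E[\zeta_0]\le a/200$. Hence $\sum_{j=1}^J\Prob(\zeta_j>2a)\le1/50$. Finally, $\Prob(\zeta_0>2a)\le1/400$ by Markov's inequality.
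\end{proof}

\subsection{Proof of Theorem \ref{th:transitive}}
Call a time $s$ \emph{slow} if the shifted trajectory $(X_{s+r})_{r\ge0}$ satisfies $\beta(K_*)>160/d$, or $\beta(K_j)>2a\,2^{-j}$ for some $0\le j\le J$. By \eqref{eq:ends} and Lemma \ref{lem:sum}, any given time is slow with probability at most $1/20$. Put
\[
T:=2\Big(\frac{160N}d+32a\Big)\ .
\]
Suppose that $\ell_T<N$, and fix an optimal decomposition. It has fewer than $N$ segments, each of diameter less than $N=K_0$. Each segment $S$ occupies a time interval, and we bound the measure of the times in this interval that are not slow.

If $\diam S\le K_*$, then every time in the interval that is more than $160/d$ away from its right endpoint is slow. These segments therefore contribute at most $160N/d$ in total.

If $\diam S>K_*$, let $j$ be the largest index such that $\diam S\le K_j$. By the same argument, the contribution of $S$ is at most $2a\,2^{-j}$. If $j<J$, then $\diam S>K_{j+1}\ge L$, so $K_j+L=2(K_{j+1}+L)\le4\diam S$. If $j=J$, then $K_j+L\le4L\le16(1+K_*)$. In both cases,
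\[
2^{-j}N\le K_j+L\le16\,(1+\diam S)\ .
\]
Since the costs $1+\diam S$ add up to less than $N$, these segments contribute at most $32a$ in total.

Thus, on the event $\{\ell_T<N\}$, the slow times in $[0,T]$ have measure at least $T/2$. Their expected measure is at most $T/20$, so $\Dlen(T)\le1/10$ by Markov's inequality. This gives $\tlen\le T$, which is \eqref{eq:goal}. \qed

\appendix

\section{Proof of Lemma \ref{lem:hyper}}\label{app:hyper}

Let $\theta:=1/8$ and $\theta':=2\theta/\sqrt3$. As in \cite{KLLM}, we replace the coordinates by Gaussian variables one at a time, and keep track of the fourth moments.

Let $b\in\R$, let $U$ be a bounded random variable with mean zero, and let $\widetilde U$ be a centered Gaussian variable with the same variance. The inequality $4|b|\,|\theta U|^3\le2b^2(\theta U)^2+2(\theta U)^4$ and the identity $6\theta'^2=8\theta^2$ give
\begin{equation}\label{eq:one}
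\begin{split}
\E\big[(b+\theta U)^4\big]&\le b^4+8\theta^2b^2\,\E[U^2]+3\theta^4\,\E[U^4]\\
&\le\E\big[(b+\theta'\widetilde U)^4\big]+3\theta^4\,\E[U^4]\ .
\end{split}
\end{equation}
For each $i$, choose an orthonormal basis $1,\chi_{i,1},\chi_{i,2},\dots$ of the functions of $\xi_i$. Write $f$ as a polynomial in the $\chi_{i,k}$, in which each monomial has at most one factor for each $i$. For a set $S$, put $L_S:=\prod_{i\in S}(1-\mathsf E_i)$. Let $h_S^\vartheta$ be obtained from $L_Sf$ by replacing each $\chi_{i,k}$ with $i\notin S$ by $\vartheta\,g_{i,k}$, where the $g_{i,k}$ are standard Gaussian variables, independent of each other and of $\xi$. Applying \eqref{eq:one} to each coordinate in turn, with all other variables fixed, we obtain
\[
\E\big[(T_\theta f)^4\big]\le\sum_S(3\theta^4)^{|S|}\,\E\big[(h_S^{\theta'})^4\big]\ .
\]
Nelson's theorem \cite{Nelson} states that the Ornstein--Uhlenbeck operator with correlation $1/\sqrt3$ is a contraction from Gaussian $L^2$ to Gaussian $L^4$. Applied conditionally on $\xi_S$, it gives
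\begin{equation}\label{eq:klm}
\E\big[(T_\theta f)^4\big]\le\sum_S(3\theta^4)^{|S|}\,\E[V_S^2]\ ,\qquad V_S:=\E\big[(h_S^{2\theta})^2\,\big|\,\xi_S\big]\ .
\end{equation}

By orthonormality, and since $2\theta\le1$,
\[
\E[V_S]=\sum_{A\supset S}(4\theta^2)^{|A|-|S|}\,\E\big[(f^A)^2\big]\ ,\qquad V_S\le\E\big[(L_Sf)^2\,\big|\,\xi_S\big]\ .
\]
Expand $L_Sf=\sum_{A\subset S}(-1)^{|A|}\mathsf E_Af$, where $\mathsf E_A:=\prod_{i\in A}\mathsf E_i$. The Cauchy--Schwarz inequality, the bounds $0\le f\le1$ and the hypothesis of the lemma yield
\[
V_S\le2^{|S|}\sum_{A\subset S}\E\big[f\,\big|\,\xi_{S\setminus A}\big]\le\gamma\,72^{|S|}\ .
\]
Using $\E[V_S^2]\le\gamma\,72^{|S|}\,\E[V_S]$ in \eqref{eq:klm}, we arrive at
\[
\E\big[(T_\theta f)^4\big]\le\gamma\sum_A\big(216\,\theta^4+4\theta^2\big)^{|A|}\,\E\big[(f^A)^2\big]\ .
\]
For $\theta=1/8$ we have $216\,\theta^4+4\theta^2<1$. The right-hand side is therefore at most $\gamma\,\E[f^2]\le\gamma\,\E[f]$. \qed

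\end{document}
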